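\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{definition*}{Definition}
\newtheorem*{question*}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sk}{\operatorname{Sk}}
\newcommand{\wW}{\widehat{W}}
\newcommand{\tphi}{\widetilde{\varphi}}

\begin{document}

\title{Legendrian barriers in closed contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Opshtein showed that prequantization bundles contain Legendrian barriers: singular Legendrian sets that meet every embedded Reeb cylinder of a given length over a closed Legendrian submanifold. We prove that every closed contact manifold contains such barriers, for arbitrarily small lengths. In dimension three, and in a class of higher dimensional manifolds that includes the standard spheres, they can be chosen to be smooth Legendrian links. We also show that the skeleton of a page of an open book is a barrier, with a sharp constant given by the angular speed of the Reeb flow.
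\end{abstract}

\maketitle

\section{Introduction}

A set of half the dimension can take away most of the room in a symplectic manifold. This was found by Biran \cite{Bi}, who showed that the complement of the Lagrangian skeleton of a polarization of high degree contains only small balls. Opshtein and Schlenk \cite{OS} discovered a contact counterpart in the $3$-sphere, where certain Legendrian graphs prevent Legendrian knots from travelling for long under a Reeb flow. Opshtein \cite{Op} then extended this to prequantization bundles of any dimension. The property in question is the following, where $\Phi^t_H$ is the contact isotopy generated by the Hamiltonian $H$.

\begin{definition*}
Let $M$ be a closed manifold with a contact form $\alpha$, and let $\delta>0$. A compact set $K\subset M$ is a \emph{$\delta$-barrier} for $\alpha$ if, for every non-empty closed Legendrian submanifold $\Lambda$ and every smooth function $H:M\times[0,\delta]\to[1,+\infty)$, the sweep
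$$
\Lambda\times[0,\delta]\longrightarrow M,\qquad (x,t)\longmapsto \Phi^t_H(x),
$$
meets $K$ or fails to be injective.
\end{definition*}

For autonomous $H$ this says that, for every contact form $\alpha'\leq\alpha$, every closed Legendrian submanifold has an $\alpha'$-Reeb chord of length at most $\delta$ to itself or to $K$. Such sets are called universal interlinkers in \cite{Op}, after the interlinking of Entov and Polterovich \cite{EP}.

\begin{thm*}[\cite{Op}]
Let $(\mathcal P,\alpha)$ be the prequantization bundle of a closed integral symplectic manifold, with fibers of length $1$. Let $\Gamma_k$ be the skeleton of a quasi-holomorphic polarization of degree $k\geq2$ of the base. Then the $k$-fold Legendrian lift $\Lambda_k$ of $\Gamma_k$ is a $\frac1k$-barrier for $\alpha$.
\end{thm*}

The circle action on $\mathcal P$ is used both to define $\Lambda_k$ and to compactify the symplectization. Our main result is that barriers exist without any such structure. We call \emph{isotropic complex} a compact set which is a finite union of (not necessarily closed) isotropic submanifolds. The skeleton of a Weinstein domain is the model for this notion.

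\begin{thm}\label{t:main}
Let $(M,\alpha)$ be any closed contact manifold of dimension $2n+1\geq3$. For every $\delta>0$ there is an isotropic complex $K\subset M$ which is a $\delta$-barrier for $\alpha$.
\end{thm}

The manifold may be non-fillable or overtwisted, and the Legendrian submanifolds need not be spin or orientable. For small $\delta$ the dimension $n$ of $K$ cannot be lowered, since a generic sweep misses a complex of dimension $n-1$.

Apart from a few low degree examples, the known barriers of \cite{OS,Op} are singular, and \cite{Op} points out that this puts them outside the usual scope of Legendrian invariants. Our second result removes the singularities in many cases. Call two contact manifolds \emph{surgery equivalent} if they are related by a finite chain of contact $(\pm1)$-surgeries along Legendrian spheres.

\begin{thm}\label{t:smooth}
Let $(M,\alpha)$ be a closed connected contact manifold which either has dimension $3$, or is surgery equivalent to the cosphere bundle of a closed manifold. For every $\delta>0$ there is a finite disjoint union of smoothly embedded Legendrian spheres which is a $\delta$-barrier for $\alpha$.
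\end{thm}

This covers the standard spheres of all dimensions; more examples are in section \ref{s:examples}.

These two theorems do not say at which scale a given complex is a barrier. The third one does, for the skeleta of pages of open books. Let $R$ be the Reeb vector field of $\alpha$, and let $f=f_1+if_2:M\to\C$ be a smooth function, with $B:=f^{-1}(0)$ and $\theta:=\arg f$. Assume that
\begin{itemize}
\item[(a)] along $B$, the form $\alpha\wedge(d\alpha)^{n-1}\wedge df_1\wedge df_2$ is a positive multiple of $\alpha\wedge(d\alpha)^n$;
\item[(b)] $d\theta(R)\geq 2\pi/\delta$ on $M\setminus B$.
\end{itemize}
Then $(B,\theta)$ is an open book, and $\alpha$ restricts to a Liouville form on each page. The \emph{skeleton} of a page is the set of its points whose forward Liouville trajectory does not reach $B$. It is an isotropic complex when the page is Weinstein, but we do not need to assume this.

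\begin{thm}\label{t:book}
Let $(M,\alpha)$ be a closed contact manifold of dimension at least $3$. Under conditions {\rm(a)} and {\rm(b)}, the skeleton of any page is a $\delta$-barrier for $\alpha$.
\end{thm}

The constant is optimal in general (section \ref{s:examples}). The theorem of \cite{Op} is the case where $f$ is equivariant under a free circle action, and we get it with weaker hypotheses. Here $\nabla'$ and $\nabla''$ are the complex linear and antilinear parts of the connection.

\begin{cor}\label{c:preq}
Let $s$ be a section of the $k$-th power of the prequantum line bundle, with $k\geq1$, such that $|\nabla''s|<|\nabla's|$ along $\{s=0\}$. Then the $k$-fold lift of its skeleton to $\mathcal P$ is a $\frac1k$-barrier.
\end{cor}

In all three theorems we prove more than is stated: the part of the symplectization lying below $M\setminus K$ has displacement energy at most $\delta$, in the sense of definition \ref{d:energy}. This supports the expectation, expressed in \cite{Op}, that the complement of a barrier is small for other invariants too.

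Let us compare with other results on chords. Hutchings and Taubes \cite{HT} proved that every Legendrian knot in a closed contact $3$-manifold has a Reeb chord. Whether its length can be bounded independently of the knot is asked in \cite{Sh}; theorem \ref{t:smooth} gives such a bound if one also allows chords to a fixed link. In higher dimensions, uniform bounds for self-chords were obtained by Mohnke \cite{Mo} for subcritical boundaries, by Bro\'ci\'c and Cant \cite{BC} for some cosphere bundles, and by Shelukhin \cite{Sh} for prequantization bundles (for relatively spin Legendrians, in the general case). These bounds involve no barrier, and so cannot be arbitrarily small. Rabah \cite{Ra} deduces chords from a Legendrian to itself or to a fixed link from generation criteria for the Fukaya category of an ambient symplectic manifold, for instance for spin Legendrians in $S^*T^n$, $n\geq3$. For cosphere bundles themselves, theorem \ref{t:smooth} follows at once from a displacement estimate of Irie \cite{Ir}, and we claim no novelty in that case. Finite sets of cotangent fibers play a similar role in the work of Ambrosioni, Biran and Cornea \cite{ABC}.

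Our method leaves the following open.

\begin{question*}
Does every closed contact manifold of dimension at least $5$ contain smooth Legendrian $\delta$-barriers for all $\delta>0$?
\end{question*}

\medskip
\noindent{\bf Organization of the paper.}
Section \ref{s:examples} contains examples and derives corollary \ref{c:preq}. Section \ref{s:idea} outlines the proofs and says which ideas are borrowed. Section \ref{s:tech} reduces all statements to an energy estimate and recalls the results we quote. Section \ref{s:reglue} proves the main technical tool. Theorems \ref{t:book}, \ref{t:smooth} and \ref{t:main} are proved in sections \ref{s:book}, \ref{s:smooth} and \ref{s:main}.

\medskip
\noindent{\bf Notation and convention.}
\begin{itemize}
\item Contact structures $\xi=\ker\alpha$ are cooriented, and contact maps preserve coorientations. The contact vector field $Y_u$ of a function $u$ satisfies $\alpha(Y_u)=u$ and $\iota_{Y_u}d\alpha=(Ru)\alpha-du$.
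\item For $U\subset M$ we set $SU:=U\times(0,\infty)$ and $S^{\leq1}U:=U\times(0,1]$. The Liouville form of $SM$ is $r\alpha$, where $r$ is the second coordinate. A contact map $j$ with $j^*\alpha'=\mu\alpha$ lifts to the map $(x,r)\mapsto(j(x),r/\mu(x))$, which preserves the Liouville forms.
\item Hamiltonian vector fields are defined by $\iota_{X_h}\omega=-dh$. The Hofer length of $(h_t)_{t\in[0,1]}$ is $\int_0^1(\max h_t-\min h_t)\,dt$.
\item A Liouville manifold is the completion $\wW$ of a Liouville domain $(W,\lambda)$. Its Liouville field is $Z$, with flow $Z^\sigma$, and its skeleton is $\sk(W):=\bigcap_{\sigma>0}Z^{-\sigma}(W)$.
\end{itemize}

\section{Examples}\label{s:examples}

\noindent{\bf Prequantization bundles.}
Let $\pi:(\mathcal P,\alpha)\to(N,\tau)$ be a prequantization bundle with fibers of length $1$. A section $s$ of the $k$-th power of the prequantum line bundle is the same as a function $f:\mathcal P\to\C$ with $Rf=2\pi ikf$, and $\nabla s$ corresponds to $df|_\xi$. The ratio of the two forms in (a) is a positive multiple of $|\nabla's|^2-|\nabla''s|^2$, so (a) is the hypothesis of corollary \ref{c:preq}. Since $d\theta(R)=2\pi k$, condition (b) holds with $\delta=\frac1k$.

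The form $\alpha-\frac1{2\pi k}d\theta$ descends to the Liouville form $\lambda$ that $s$ defines on $N\setminus\{s=0\}$. Each page is a $k$-sheeted cover of $N\setminus\{s=0\}$ on which $\alpha=\pi^*\lambda$. Its skeleton is therefore a horizontal lift of the skeleton of $\lambda$ with $k$ equidistributed points in each fiber, which is the set $\Lambda_k$ of \cite{Op}. So corollary \ref{c:preq} follows from theorem \ref{t:book}.

The degree $k=1$ is set aside in \cite{Op} because of the linear sections on $\C P^n$. The one-fold lift of their skeleton is a point, and the corollary does hold for it, in agreement with Mohnke's result for the sphere \cite{Mo}.

\medskip
\noindent{\bf Optimality of theorem \ref{t:book}.}
On the sphere $\{\pi|z|^2=1\}\subset\C^{n+1}$, with Reeb flow $z\mapsto e^{2\pi it}z$, take $f=z_0^k+\dots+z_n^k$ with $k$ even. The skeleton $K$ of the page $\{\theta=0\}$ is a $\frac1k$-barrier. This page contains the Legendrian sphere $\Lambda_0$ of real points. Given $\delta<\frac1k$, choose $0<\eps<\frac1k-\delta$. During the time interval $[0,\delta]$, the Reeb flow carries $e^{2\pi i\eps}\Lambda_0$ through pairwise distinct pages, all different from $\{\theta=0\}$. Hence $K$ is not a $\delta$-barrier.

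\medskip
\noindent{\bf Manifolds with smooth barriers.}
Attaching a critical Weinstein handle performs a $(-1)$-surgery on the boundary, and $D^*S^{n+1}$ is a ball with one critical handle. So theorem \ref{t:smooth} applies to the standard sphere $S^{2n+1}$, and to the boundary of any Weinstein domain made of a ball and critical handles.

Moreover, two contact structures $\xi,\xi'$ on $M$ that are homotopic as almost contact structures are surgery equivalent. Indeed, the open book with page $T^*S^n$ and monodromy a negative Dehn twist is an overtwisted sphere $(S^{2n+1},\xi_{\rm ot})$ \cite{CMP}. It is obtained from the standard sphere by two surgeries, which can be performed in a Darboux ball. Thus $\xi$ is surgery equivalent to $\xi\#\xi_{\rm ot}$ and $\xi'$ to $\xi'\#\xi_{\rm ot}$, and these two sums are contactomorphic by \cite{BEM}. For instance, since $\pi_5(SO(5)/U(2))=0$, theorem \ref{t:smooth} applies to every contact structure on $S^5$.

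\section{Idea of proof}\label{s:idea}

As in \cite{OS,Op}, we start from Mohnke's construction \cite{Mo}. It turns an embedded sweep of length $T$ in $M\setminus K$ into a closed Lagrangian submanifold of $S^{\leq1}(M\setminus K)$, whose periods are the multiples of a number close to $T$. As in \cite{Mo,Sh}, we then want to displace this submanifold with small energy and apply Chekanov's inequality. That inequality can fail in a symplectization, because of the negative end \cite{Mu,Sh}. So the barrier has two tasks. Its removal must allow an exact embedding into a Liouville manifold, and it must make the displacement cheap.

For theorem \ref{t:book}, the first task is carried out by a known contact flow, which pushes the complement of the skeleton of a page into a contactization \cite{Gi2,CM,HS}. For the second we use the map $F=\sqrt r\,f:SM\to\C$. With this homogeneity, the Poisson bracket of the two components of $F$ does not depend on $r$, and after a normalization of $f$ it is almost bounded below by $\pi/\delta$. The flow of the first component thus crosses the unit disc quickly. The only trajectories that fall into the negative end are those over the skeleton.

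Theorems \ref{t:main} and \ref{t:smooth} rest on another observation. Cut $M$ along a Liouville hypersurface and reglue by a symplectomorphism. The complement of the skeleton of the hypersurface does not change, which is classical for surgeries. We show that the two complements can be identified with a \emph{bounded conformal factor}. The proof shrinks the gluing map by conjugation with the Liouville flow, a standard device, inside a layer whose thickness shrinks more slowly. Barriers at all scales can then be carried from one manifold to the other, at the cost of adding the skeleton to them.

For theorem \ref{t:smooth}, this reduces the problem to cosphere bundles. For theorem \ref{t:main}, it reduces the problem to the boundary of $\wW\times\C$, where $W$ is the page of an open book. There we take the product of a barrier in $\wW$ and a star in $\C$, as Opshtein and Schlenk do for two discs \cite{OS}. The barrier in $\wW$ is the cone over a barrier in the binding $\partial W$, which we get by induction on the dimension.

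\section{Technical preliminaries}\label{s:tech}

\subsection{The energy of an open subset.}

\begin{definition}\label{d:energy}
For an open set $U\subset M$, let $e(U,\alpha)\in[0,\infty]$ be the infimum of the numbers $E$ with the following property. Every compact set $A\subset S^{\leq1}U$ has a neighbourhood in $SU$ with an exact symplectic embedding $\iota$ into a Liouville manifold of the same dimension, such that $\iota(A)$ is displaced from itself by a compactly supported Hamiltonian of Hofer length at most $E$.
\end{definition}

Exactness means that $\iota$ pulls back the Liouville form to $r\alpha$ plus an exact form.

\begin{lemma}\label{l:mono}
If $j:U\to U'$ is a contact embedding between manifolds of the same dimension, and $j^*\alpha'\geq c\,\alpha$ for a constant $c>0$, then $e(U,\alpha)\leq e(U',\alpha')/c$.
\end{lemma}

\begin{proof}
Write $j^*\alpha'=\mu\alpha$. The map $(x,r)\mapsto(j(x),cr/\mu(x))$ sends $S^{\leq1}U$ into $S^{\leq1}U'$ and pulls back the Liouville form to $c\,r\alpha$. Compose it with an embedding given by the definition of $e(U',\alpha')$, and divide the Liouville form of the target by $c$. This divides Hofer lengths by $c$.
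\end{proof}

\begin{remark}\label{r:cutoff}
Let $h$ be a Hamiltonian with values in $[0,E]$ whose flow exists on a compact set $A$ up to time $1$, and suppose that these trajectories stay in an open set $O$. Multiply $h$ by a cut-off function which equals $1$ near the union of these trajectories. We get a Hamiltonian with compact support in $O$, with values in $[0,E]$, and with the same flow on $A$.
\end{remark}

\subsection{From energy to barriers.}
We use Chekanov's theorem in the following form. It holds because a Liouville manifold is tame and has no non-constant holomorphic spheres, while by Stokes' formula a non-constant holomorphic disc on $L$ has area at least $a$.

\begin{theorem}[\cite{Ch}]\label{t:chekanov}
Let $L$ be a closed Lagrangian submanifold of a Liouville manifold, and assume that the periods of the Liouville form on $L$ lie in $a\Z$, with $a>0$. Then every compactly supported Hamiltonian that displaces $L$ has Hofer length at least $a$.
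\end{theorem}

The next statement is Mohnke's argument, in the time-dependent form used in \cite{Op}.

\begin{proposition}\label{p:mohnke}
If $K\subset M$ is compact and $e(M\setminus K,\alpha)\leq\delta$, then $K$ is a $\delta$-barrier for $\alpha$.
\end{proposition}

\begin{proof}
Suppose that a sweep $\Psi(x,t)=\Phi^t_H(x)$ is injective on $\Lambda\times[0,\delta]$ and misses $K$. We may assume $\Lambda$ connected. Extend $H$ to later times as a smooth positive function. Since each $\Phi^t_H(\Lambda)$ is Legendrian,
$$
\Psi^*\alpha=\mu\,dt,\qquad\text{where }\mu(x,t):=H(\Psi(x,t),t)>0.
$$
In particular $\Psi$ is an immersion. By compactness it embeds $\Lambda\times[0,T]$ into $M\setminus K$ for some $T>\delta$. The planar domain
$$
\Omega:=\{(t,\rho)\;|\;0<t<T,\ 0<\rho<\min\nolimits_{x}\mu(x,t)\}
$$
is an open disc of area larger than $\delta$, because $\mu\geq1$ for $t\leq\delta$. So it contains a smooth embedded circle $\gamma$ enclosing an area $a>\delta$. The map
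$$
(x,t,\rho)\longmapsto\big(\Psi(x,t),\ \rho/\mu(x,t)\big)
$$
embeds $\Lambda\times\Omega$ into $S^{\leq1}(M\setminus K)$ and pulls back $r\alpha$ to $\rho\,dt$. The image $L$ of $\Lambda\times\gamma$ is thus a closed Lagrangian submanifold with periods in $a\Z$. An exact embedding preserves the periods. Since $e(M\setminus K,\alpha)<a$, definition \ref{d:energy} applied to $A=L$ contradicts theorem \ref{t:chekanov}.
\end{proof}

\subsection{Regluing, surgeries and open books.}\label{s:defreglue}
Let $(W,\lambda)$ be a Liouville domain of dimension $2n$, and give $\wW\times\R$ the contact form $dt+\lambda$. A \emph{block} in $M$ is a contact embedding into $M$ of a neighbourhood of $W\times[0,a]$, for some $a>0$. Its \emph{core} is $K_0:=\sk(W)\times\{0\}$.

Let $\varphi$ be a diffeomorphism of $\wW$ and $g$ a function on $\wW$, both with compact support in the interior of $W$, such that
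\begin{equation}\label{e:gluing}
\varphi^*\lambda=\lambda+dg,\qquad\max|g|<a/2.
\end{equation}
The map $\tphi(x,t):=(\varphi(x),t-g(x))$ preserves $dt+\lambda$. Remove $W\times[0,a]$ from $M$ and insert instead
$$
E_\varphi:=\{(x,t)\in W\times\R\;|\;0\leq t\leq a-g(\varphi^{-1}(x))\},
$$
glued by the identity along the bottom and lateral faces, and by $\tphi$ along the top face. We get a closed contact manifold $M^\varphi$, which also contains $K_0$.

The bound on $g$ is no restriction. For $\sigma\geq0$ set
\begin{equation}\label{e:shrink}
\varphi_\sigma:=Z^{-\sigma}\circ\varphi\circ Z^\sigma,\qquad g_\sigma:=e^{-\sigma}g\circ Z^\sigma.
\end{equation}
Then $\varphi_\sigma^*\lambda=\lambda+dg_\sigma$, and both are supported in $Z^{-\sigma}(W)$. More generally, any symplectomorphism with compact support in the interior of $W$ is isotopic, through such maps, to one that satisfies \eqref{e:gluing}; see \cite[Section 7.3]{Ge}. We need two cases of this construction.

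\smallskip
\noindent\emph{Surgeries.} A Legendrian sphere is the core of a block with $W$ a disc cotangent bundle of $S^n$. When $\varphi$ is a Dehn twist or its inverse, $M^\varphi$ is the result of a contact $(\pm1)$-surgery along this sphere \cite[Section 9]{Av}.

\begin{theorem}[Ding--Geiges \cite{DG}]\label{t:dg}
Every closed connected contact $3$-manifold is obtained from the standard $S^3$ by contact $(\pm1)$-surgeries along a Legendrian link.
\end{theorem}

\noindent\emph{Open books.} Write points of $\C$ as $w=\sqrt{s/\pi}\,e^{2\pi it}$, so that the radial Liouville form is $s\,dt$. Let $M_W$ be the contact boundary at infinity of $\wW\times\C$. Its symplectization is
$$
SM_W=(\wW\times\C)\setminus(\sk(W)\times\{0\}).
$$
The manifold $M_W$ is the open book with page $W$ and trivial monodromy. Its binding is $\partial W\times\{0\}$, and the complement of the binding is identified with $\{s=1\}=\wW\times\R/\Z$, with the form $dt+\lambda$. So $W\times[0,\frac12]$ is a block in $M_W$, and $M_W^\varphi$ is the contact open book with page $W$ and return map $\varphi^{-1}$. Giroux's existence theorem for open books with Weinstein pages therefore reads as follows.

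\begin{theorem}[{\cite[Th\'eor\`eme 10]{Gi}; see also \cite{BCHH}}]\label{t:giroux}
Every closed connected contact manifold of dimension at least $3$ is contactomorphic to $M_W^\varphi$, for some Weinstein domain $W$ and some $\varphi$ as in \eqref{e:gluing}.
\end{theorem}

The skeleton of a Weinstein domain is a finite union of stable manifolds of critical points, and $\lambda$ vanishes on each of them \cite[Chapter 11]{CE}. In this case the core $K_0$ is an isotropic complex.

\section{Regluing with a bounded conformal factor}\label{s:reglue}

We keep the notation of section \ref{s:defreglue}.

\begin{proposition}\label{p:reglue}
There is a contactomorphism $j:M^\varphi\setminus K_0\to M\setminus K_0$ such that, for any contact forms $\alpha$ on $M$ and $\alpha^\varphi$ on $M^\varphi$, there is a constant $C$ with
$$
C^{-1}\alpha^\varphi\leq j^*\alpha\leq C\alpha^\varphi.
$$
\end{proposition}

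We first work in the model. Put $\beta:=dt+\lambda$ and $Y^+:=\wW\times(0,\infty)$.

\begin{lemma}\label{l:halfspace}
There is a contactomorphism $J$ of $Y^+$ such that:
\begin{enumerate}
\item $J^*\beta=e^\kappa\beta$ with $\kappa$ bounded;
\item $J\circ\tphi=\mathrm{id}$ on $\{t>a/2+\max|g|\}$;
\item $J=\mathrm{id}$ outside $W'\times(0,\infty)$, for a compact set $W'$ in the interior of $W$;
\item every point $(x,0)$ with $x\notin\sk(W)$ has a neighbourhood $O$ in $\wW\times\R$ such that $J=\mathrm{id}$ on $O\cap Y^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: shrinking the gluing map.} Let $D^\sigma(x,t):=(Z^\sigma(x),e^\sigma t)$. This is the flow of the contact vector field $Y:=Z+t\partial_t$, and $\beta(Y)=t$. With the notation \eqref{e:shrink}, the maps
$$
\tphi_\sigma:=D^{-\sigma}\circ\tphi\circ D^\sigma:\ (x,t)\longmapsto(\varphi_\sigma(x),\,t-g_\sigma(x))
$$
preserve $\beta$. The isotopy $\sigma\mapsto\tphi_\sigma$ is generated by $(\tphi_\sigma)_*Y-Y$, so its contact Hamiltonian is
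$$
h_\sigma=t\circ\tphi_\sigma^{-1}-t=e^{-\sigma}\,h\circ Z^\sigma,\qquad\text{where }h:=g\circ\varphi^{-1}.
$$
This function does not depend on $t$ and vanishes outside $Z^{-\sigma}(W)\times\R$. Since $Z$ is invariant under its own flow, both $h_\sigma$ and $dh_\sigma(Z)$ are $O(e^{-\sigma})$, uniformly on $\wW$.

\smallskip
\emph{Step 2: cutting off in a thin layer.} Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,a/4]$ and $\chi=1$ on $[a/2,\infty)$. Let $(\Psi_\sigma)_{\sigma\geq0}$ be the contact isotopy of $\wW\times\R$ which starts at the identity and has the Hamiltonian
$$
H_\sigma(x,t):=\chi(e^{\sigma/2}t)\,h_\sigma(x).
$$
The contact vector field of a function $H$ is
$$
\big(H-dH(Z)\big)\partial_t+(\partial_tH)Z+X^W_H,
$$
where $X^W_H$ is the Hamiltonian vector field of $H(\cdot,t)$ on $\wW$. For $H_\sigma$ it vanishes outside $W\times\R$ and its $\partial_t$-component is bounded, so $\Psi_\sigma$ exists for all $\sigma\geq0$. It fixes $\{t\leq0\}$ pointwise, hence preserves $Y^+$. We need two estimates.

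First, the Lie derivative of $\beta$ along this vector field is $(\partial_tH_\sigma)\beta$, and $\partial_tH_\sigma=O(e^{-\sigma/2})$ is integrable in $\sigma$. Hence
\begin{equation}\label{e:factor}
\Psi_\sigma^*\beta=e^{\kappa_\sigma}\beta,\qquad\text{with }|\kappa_\sigma|\text{ bounded independently of }\sigma.
\end{equation}
Second, $\chi(u)\leq4u/a$ for $u\geq0$. Along a trajectory in $Y^+$ this gives
$$
|\dot t|=\chi(e^{\sigma/2}t)\,\big|h_\sigma-dh_\sigma(Z)\big|\leq\mathrm{const}\cdot e^{-\sigma/2}\,t.
$$
So there is a constant $c>0$ such that
\begin{equation}\label{e:height}
t(\Psi_\sigma(p))\geq c\,t(p)\qquad\text{for all }p\in Y^+\text{ and }\sigma\geq0.
\end{equation}

\smallskip
\emph{Step 3: passing to the limit.} On the open set $G_\sigma:=\{t>\frac a2e^{-\sigma/2}\}$ we have $H_\sigma=h_\sigma$. Let $\eta>0$. By \eqref{e:height}, for $\sigma$ larger than some $\sigma(\eta)$, the map $\Psi_\sigma$ sends $\{t>\eta\}$ into $G_\sigma$. From then on these points follow the isotopy $\tphi_\sigma$, so the map
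$$
J_\sigma:=\tphi_\sigma^{-1}\circ\Psi_\sigma
$$
is independent of $\sigma$ on $\{t>\eta\}$. The limit $J:=\lim_{\sigma\to\infty}J_\sigma$ is therefore an injective local contactomorphism defined on $Y^+$. It satisfies (1) by \eqref{e:factor}. It takes values in $Y^+$ by \eqref{e:height}, because $\tphi_\sigma^{-1}$ changes $t$ by at most $e^{-\sigma}\max|g|$.

To see that $J$ is onto, let $p'\in Y^+$. Since $t(\tphi_\sigma(p'))\geq t(p')-e^{-\sigma}\max|g|$, there is $\sigma_1$ such that $\tphi_\sigma(p')\in G_\sigma$ for all $\sigma\geq\sigma_1$. For these $\sigma$, the curve $\sigma\mapsto\tphi_\sigma(p')$ is a trajectory of $H_\sigma$. So it equals $\Psi_\sigma(p)$, where $p:=\Psi_{\sigma_1}^{-1}(\tphi_{\sigma_1}(p'))\in Y^+$, and $J(p)=p'$. If $t(p')>a/2+\max|g|$ we can take $\sigma_1=0$, and then $p=\tphi(p')$. This proves (2).

Property (3) holds with $W'=Z^{-\eps}(W)$, for $\eps>0$ so small that $W'$ contains the supports of $\varphi$ and $g$. For (4), choose $\sigma_0$ and a neighbourhood $O'$ of $x$ disjoint from $Z^{-\sigma_0}(W)$, and set $O:=O'\times\{t<\frac a4e^{-\sigma_0/2}\}$. The function $H_\sigma$ vanishes on $O$ for all $\sigma$: because of $\chi$ when $\sigma\leq\sigma_0$, and because of $h_\sigma$ when $\sigma\geq\sigma_0$. Also $\tphi_\sigma=\mathrm{id}$ on $O$ for $\sigma\geq\sigma_0$. Hence $J=\mathrm{id}$ on $O\cap Y^+$.
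\end{proof}

\begin{proof}[Proof of proposition \ref{p:reglue}]
By (2), $J$ maps $\tphi(\{t>a\})=\{t>a-g\circ\varphi^{-1}\}$ onto $\{t>a\}$. Together with (3), this shows that $J$ maps $E_\varphi\cap\{t>0\}$ bijectively onto $W\times(0,a]$. Define $j$ to be $J$ on this set, and the identity on the rest of $M^\varphi\setminus K_0$. The two definitions fit together smoothly: along the top face by (2), along the lateral face by (3), and along the bottom face minus $K_0$ by (4). So $j$ is a contactomorphism onto $M\setminus K_0$.

Take for $\alpha$ a form equal to $\beta$ near the block, and for $\alpha^\varphi$ the form it induces on $M^\varphi$. The inequalities then follow from (1). They follow for all other choices because $M$ and $M^\varphi$ are compact.
\end{proof}

\section{Skeleta of pages: proof of theorem \ref{t:book}}\label{s:book}

Multiplying $f$ by a constant of modulus $1$, we may assume that the given page is $P:=\{f_1=0,\,f_2<0\}$. Let $K$ be its skeleton and $P':=\{f_1=0,\,f_2>0\}$ the opposite page. We fix $E>\delta$ and show that $K$ is compact and $e(M\setminus K,\alpha)\leq E$. The theorem then follows from proposition \ref{p:mohnke}.

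\subsection{Normalization.}
Write $Y_u=uR+\zeta_u$ with $\zeta_u\in\xi$, and define
$$
m:=f_1\,Rf_2-f_2\,Rf_1,\qquad q:=df_2(\zeta_{f_1}),\qquad b:=\tfrac12m+q.
$$
The function $q$ is the Poisson bracket of $f_1$ and $f_2$ along $\xi$, so that
$$
n\,\alpha\wedge(d\alpha)^{n-1}\wedge df_1\wedge df_2=q\,\alpha\wedge(d\alpha)^n.
$$
Thus (a) says that $q>0$ on $B$. Since $m=|f|^2d\theta(R)$ off $B$, condition (b) says that $m\geq2\kappa|f|^2$, where $\kappa:=\pi/\delta$.

\begin{lemma}\label{l:normal}
After multiplying $f$ by a positive function, we may assume that $|f|<1$ and that $b\geq b_0$ on $M$, for a constant $b_0>\pi/E$.
\end{lemma}

\begin{proof}
Replace $f$ by $f/\sqrt{\eps^2+|f|^2}$. This divides $m$ by $\eps^2+|f|^2$. It multiplies $q$ by the Jacobian determinant of $w\mapsto w/\sqrt{\eps^2+|w|^2}$ at $w=f$, which is $\eps^2/(\eps^2+|f|^2)^2$. So the new function $b_\eps$ satisfies
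$$
b_\eps\ \geq\ \frac{\kappa|f|^2}{\eps^2+|f|^2}+\frac{\eps^2q}{(\eps^2+|f|^2)^2}
\ =\ \kappa+\frac{\eps^2}{\eps^2+|f|^2}\left(\frac q{\eps^2+|f|^2}-\kappa\right).
$$
Since $q>0$ on $B$, there is $c>0$ such that $q\geq2\kappa c$ on $\{|f|^2\leq c\}$. For $\eps^2\leq c$, the last term is non-negative on this set, and it is $O(\eps^2)$ on its complement. As $\kappa>\pi/E$, any small $\eps$ will do.
\end{proof}

This change does not affect $B$, $\theta$, $K$ or conditions (a) and (b). From now on $f$ is normalized in this way. Put $Y_i:=Y_{f_i}$ and $\ell:=m+q$, so that $\ell\geq b_0$. From $Y_u=uR+\zeta_u$ we get
\begin{equation}\label{e:Y}
\begin{aligned}
Y_1f_1&=f_1\,Rf_1,&\qquad Y_1f_2&=\ell+f_2\,Rf_1,\\
Y_2f_2&=f_2\,Rf_2,&\qquad Y_2f_1&=-\ell+f_1\,Rf_2.
\end{aligned}
\end{equation}

\begin{lemma}\label{l:skeleton}
The set $K$ consists of the points of $P$ whose forward $Y_1$-orbit stays in $P$. It is compact. The open set $U:=\{f_2>0\}$ is forward invariant under $Y_1$, and the forward orbit of every point of $M\setminus K$ enters $U$.
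\end{lemma}

\begin{proof}
By \eqref{e:Y}, $Y_1$ is tangent to $\{f_1=0\}=P\cup B\cup P'$, and $Y_1f_2>0$ on $\{f_2=0\}$. So $U$ is forward invariant, and orbits that reach $B$ enter $U$. On $P$ we have $m=-f_2\,Rf_1>0$, hence $Rf_1>0$, and $\iota_{Y_1}d\alpha$ restricts to $(Rf_1)\alpha$. Thus $Y_1$ is a positive multiple of the Liouville field of $P$, which gives the description of $K$. The complement of $K$ in the compact set $P\cup B$ is formed by the points whose orbit enters $U$. It is open, so $K$ is compact.

It remains to consider orbits in $\{f_1\neq0\}$. By \eqref{e:Y}, the function $f_2/|f_1|$ increases along them at the rate $\ell/|f_1|\geq b_0$. So they enter $U$ as well.
\end{proof}

\subsection{Displacement.}
Let $F=F_1+iF_2:=\sqrt r\,f$, a function on $SM$. The Hamiltonian vector field of $F_1$ for the form $d(r\alpha)$ is
$$
X=r^{-1/2}\big(\tfrac12f_1R+\zeta_{f_1}\big)-r^{1/2}(Rf_1)\,\partial_r.
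$$
Consequently
\begin{equation}\label{e:X}
XF_1=0,\qquad XF_2=\tfrac12m+q=b\geq b_0,\qquad X\sqrt r=-\tfrac12Rf_1.
\end{equation}

\begin{lemma}\label{l:complete}
The trajectories of $X$ that start in $S(M\setminus K)$ stay in $S(M\setminus K)$ and exist for all positive times.
\end{lemma}

\begin{proof}
The hypersurface $\{F_1=0\}$ is invariant, and on it $X$ projects to $r^{-1/2}Y_1$. So the first claim follows from lemma \ref{l:skeleton}.

Suppose that a trajectory has a finite maximal interval of existence $[0,T)$. By \eqref{e:X}, $\sqrt r$ is a Lipschitz function of the time $t$. Since $M$ is compact, its limit at $T$ must be $0$, and so $\sqrt r\leq C(T-t)$. Then $F\to0$ as $t\to T$. As $F_1$ is constant and $F_2$ is increasing, we have $F_1=0$ and $F_2<0$ along the whole trajectory. Its projection to $M$ therefore stays in $P$. This projection is an orbit of $Y_1$, followed during the time $\int_0^Tr^{-1/2}dt=\infty$. Hence the trajectory starts in $SK$.
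\end{proof}

Since $\int_{-1}^12\sqrt{1-x^2}\,dx=\pi<b_0E$, there is a smooth non-decreasing function $h:\R\to[0,E]$ such that
$$
b_0\,h'(x)\geq2\sqrt{1-x^2}\qquad\text{for }|x|\leq1.
$$
Let $A\subset S^{\leq1}(M\setminus K)$ be compact. The time-one map of the Hamiltonian $h(F_1)$ moves each point along $X$ during the time $h'(F_1)$, so it is defined on $A$ by lemma \ref{l:complete}. It keeps $F_1$ fixed and increases $F_2$ by at least $2\sqrt{1-F_1^2}$. Since $|F|<1$ on $A$, the image of $A$ lies in $\{|F|>1\}$ and is disjoint from $A$. By remark \ref{r:cutoff}, $A$ is displaced by a Hamiltonian of Hofer length at most $E$ with compact support in $S(M\setminus K)$.

\subsection{Embedding into a Liouville manifold.}
Let $U_0$ be a relatively compact open subset of $M\setminus K$ such that $SU_0$ contains $A$ and the support of this Hamiltonian. It remains to embed $SU_0$ exactly into a Liouville manifold. By lemma \ref{l:skeleton} and compactness, the flow of $Y_1$ at a large time is a contactomorphism that sends $U_0$ into $U$. So the next lemma ends the proof of theorem \ref{t:book}.

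\begin{lemma}\label{l:embed}
The symplectization $SU$ has an exact embedding into a Liouville manifold of the same dimension.
\end{lemma}

\begin{proof}
On $U$, the Reeb field of $\beta:=\alpha/f_2$ is $Y_2$. It is complete on $U$, because its flow preserves $\{f_2=0\}$. By \eqref{e:Y},
$$
Y_2(f_1/f_2)=-\ell/f_2\leq-b_0.
$$
So each orbit in $U$ crosses $P'$ exactly once, transversally. The flow therefore identifies $(U,\beta)$ with $(P'\times\R,\,dt+\lambda')$, where $\lambda':=\beta|_{P'}$ is a Liouville form.

The Hamiltonian of $Y_1$ with respect to $\beta$ is $f_1/f_2$. Hence $\iota_{Y_1}d\beta$ restricts to $-(\ell/f_2)\lambda'$ on $P'$, and the Liouville field of $\lambda'$ is
$$
Z'=-(f_2/\ell)\,Y_1.
$$
It extends smoothly to the compact manifold $P'\cup B$ and vanishes on $B$, so it is complete. By \eqref{e:Y}, $Z'f_2\leq-f_2/2$ on $P'\cap\{f_2\leq c\}$ for some small $c>0$. Thus $P'$ is the completion of the Liouville domain $P'\cap\{f_2\geq c\}$.

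Now $SU$ is identified with $P'\times\R\times(0,\infty)$, with the Liouville form $\rho(dt+\lambda')$. The embedding
$$
(x,t,\rho)\longmapsto\big((Z')^{\log\rho}(x),\,t,\,\rho\big)\in P'\times\R^2
$$
pulls back $\lambda'+\rho\,dt$ to this form. Finally, $\lambda'+\rho\,dt$ differs by an exact form from the Liouville form of $P'\times\C$.
\end{proof}

\section{Smooth barriers: proof of theorem \ref{t:smooth}}\label{s:smooth}

In this section a \emph{link} is a finite disjoint union of embedded Legendrian spheres. Say that a closed contact manifold has \emph{fine links} if the infimum of $e(M\setminus K,\alpha)$ over all links $K$ is zero. By lemma \ref{l:mono}, this does not depend on the contact form. By proposition \ref{p:mohnke}, we have to show that the manifolds of theorem \ref{t:smooth} have fine links. We start from the following result.

\begin{theorem}[{Irie \cite[Theorem 1.1]{Ir}}]\label{t:irie}
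For each $d$ there is a constant $c_d$ with the following property. Let $Q'$ be a non-compact Riemannian $d$-manifold without boundary, and let $r(Q')$ be its inner radius, that is, the supremum of $\operatorname{dist}(x,Q'\setminus Q'')$ over all compact sets $Q''\subset Q'$ and all $x\in Q''$. Then every compact subset of $\{|p|<1\}\subset T^*Q'$ has displacement energy at most $c_d\,r(Q')$ in $T^*Q'$.
\end{theorem}

\begin{lemma}\label{l:cosphere}
The cosphere bundle of a closed Riemannian manifold $Q$ of dimension $n+1\geq2$ has fine links.
\end{lemma}

\begin{proof}
Let $F\subset Q$ be a finite $\eps$-dense set, and let $K$ be the union of the fibers of $S^*Q$ over $F$. This is a link, and $Q\setminus F$ has inner radius at most $\eps$. For the canonical contact form $\alpha$, the set $S^{\leq1}(S^*Q\setminus K)$ is the subset $\{0<|p|\leq1\}$ of $T^*(Q\setminus F)\subset T^*Q$. After rescaling the fibers by a factor $2$, theorem \ref{t:irie} gives $e(S^*Q\setminus K,\alpha)\leq2c_{n+1}\eps$.
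\end{proof}

\begin{lemma}\label{l:surgery}
Suppose that one of $M$, $M'$ is obtained from the other by a contact $(\pm1)$-surgery. If $M'$ has fine links, so does $M$.
\end{lemma}

\begin{proof}
Fix contact forms $\alpha$ and $\alpha'$. The core of the block used for the surgery is a Legendrian sphere $V$ in $M$ and a Legendrian sphere $V'$ in $M'$. Proposition \ref{p:reglue} gives a contactomorphism $j:M\setminus V\to M'\setminus V'$ with $j^*\alpha'\geq C^{-1}\alpha$.

Let $K'\subset M'$ be a link with $e(M'\setminus K',\alpha')\leq\eps$. Finitely many contact vector fields span all tangent spaces of $M'$, and $\dim K'+\dim V'<\dim M'$. By Sard's theorem there are contactomorphisms $\psi$ of $M'$, arbitrarily $C^1$-close to the identity, with $\psi(K')\cap V'=\emptyset$. Choose one with $(\psi^{-1})^*\alpha'\geq\frac12\alpha'$. Then
$$
K:=V\cup j^{-1}(\psi(K'))
$$
is a link, and $\psi^{-1}\circ j$ embeds $M\setminus K$ into $M'\setminus K'$. Lemma \ref{l:mono} gives $e(M\setminus K,\alpha)\leq2C\eps$, where $C$ does not depend on $\eps$.
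\end{proof}

By these two lemmas, every manifold that is surgery equivalent to a cosphere bundle has fine links. By theorem \ref{t:dg}, every closed connected contact $3$-manifold is surgery equivalent to $S^3$, hence to $S^*S^2$. This proves theorem \ref{t:smooth}. \qed

\section{Proof of theorem \ref{t:main}}\label{s:main}

The induction requires a displacement that takes place in the symplectization itself. We therefore prove the following more precise statement, which includes the dimension $1$.

\begin{proposition}\label{p:induction}
Let $(M,\alpha)$ be a closed contact manifold of dimension $2n+1\geq1$, and let $\delta>0$. There is an isotropic complex $K\subset M$ such that:
\begin{enumerate}
\item for every compact set $A\subset S^{\leq1}(M\setminus K)$ there is a smooth function $h:SM\to[0,\delta]$, with compact support in $S(M\setminus K)$, whose time-one map sends $A$ into $\{r>1\}$;
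\item if $n\geq1$ and $M$ is connected, then $S(M\setminus K)$ has an exact embedding into a Liouville manifold of the same dimension.
\end{enumerate}
\end{proposition}

For connected $M$ of dimension at least $3$, this gives $e(M\setminus K,\alpha)\leq\delta$, so $K$ is a $\delta$-barrier by proposition \ref{p:mohnke}. If $M$ is not connected, we take the union of barriers of its components. So proposition \ref{p:induction} implies theorem \ref{t:main}.

\begin{proof}
We argue by induction on $n$. Property (1) can be checked on each component, so we assume $M$ connected.

\smallskip
\emph{The case $n=0$.} Here $M$ is a circle and $\alpha=dt$. Let $K$ be any non-empty finite set whose complementary arcs have length at most $\delta$. Over an arc $(t_0,t_1)$, the Hamiltonian $t_1-t$ takes values in $[0,\delta]$ and its vector field is $\partial_r$. Remark \ref{r:cutoff} gives (1). Note that $K$ can be chosen to contain a given point.

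\smallskip
\emph{Reduction to a product.} Let $n\geq1$. By theorem \ref{t:giroux} we may assume that $M=M_W^\varphi$, with $W$ a Weinstein domain. Its boundary $B:=\partial W$ is a closed manifold of dimension $2n-1$, with the contact form $\alpha_B:=\lambda|_B$. The Liouville flow identifies $\wW\setminus\sk(W)$ with $SB$. Let $\rho:\wW\to[0,\infty)$ be the radial coordinate of $SB$, extended continuously by $0$ on $\sk(W)$. In the same way, $\C\setminus\{0\}$ is the symplectization of $(\R/\Z,dt)$, with radial coordinate $s$. On $X:=\wW\times\C$ set
$$
\nu:=\max(\rho,s).
$$
This function is continuous and proper, it is homogeneous of degree $1$ for the Liouville flow, and $SM_W=\{\nu>0\}$. Since $M_W$ is compact, the ratio of $\nu$ to the radial coordinate of any contact form on $M_W$ is bounded.

Let $j:M\setminus K_0\to M_W\setminus K_0$ be the contactomorphism of proposition \ref{p:reglue}, and let $\widehat\jmath:S(M\setminus K_0)\to X$ be its lift. Because the conformal factor of $j$ is bounded, there is a constant $c>0$ such that
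\begin{equation}\label{e:nu}
\nu\circ\widehat\jmath\leq c\,r.
\end{equation}

\smallskip
\emph{The barrier.} Apply the induction hypothesis to $(B,c\,\alpha_B)$, and the case $n=0$ to $(\R/\Z,c\,dt)$, both with $\delta/2$ in place of $\delta$. We get an isotropic complex $K_B\subset B$ and a finite set $F\subset\R/\Z$, which we choose to contain $0$. Define the closed sets
$$
\Gamma_1:=\sk(W)\cup SK_B\subset\wW,\qquad\Gamma_2:=\{0\}\cup SF\subset\C,\qquad\Gamma:=\Gamma_1\times\Gamma_2.
$$
The set $\Gamma$ contains $\{\nu=0\}$ and is invariant under the Liouville flow. So $X\setminus\Gamma=S(M_W\setminus K')$ for a compact set $K'\subset M_W$. Explicitly, $K'$ is the union of $K_B$, which lies in the binding, and of $\Gamma_1\times F\subset\wW\times\R/\Z$. Now $\Gamma_1$ is a finite union of submanifolds on which $\lambda$ vanishes. Hence $K'$ is an isotropic complex. It contains $K_0=\sk(W)\times\{0\}$ because $0\in F$. Set
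$$
K:=K_0\cup j^{-1}(K'\setminus K_0)\subset M.
$$
This is a finite union of isotropic submanifolds. Its complement $j^{-1}(M_W\setminus K')$ is open, so $K$ is an isotropic complex. The map $\widehat\jmath$ identifies $S(M\setminus K)$ with $X\setminus\Gamma$ and preserves the Liouville forms, which proves (2).

\smallskip
\emph{The displacement.} Let $A\subset S^{\leq1}(M\setminus K)$ be compact. By \eqref{e:nu}, $A':=\widehat\jmath(A)$ is a compact subset of $\{\nu\leq c\}\setminus\Gamma$. The sets $\Gamma_1\cap\{\rho\leq c\}$ and $\Gamma_2\cap\{s\leq c\}$ are compact and their product misses $A'$. So they have open neighbourhoods $N_1\subset\wW$ and $N_2\subset\C$ with $A'\cap(N_1\times N_2)=\emptyset$. The sets
$$
A_1:=\{\rho\leq c\}\setminus N_1,\qquad A_2:=\{s\leq c\}\setminus N_2
$$
are compact and disjoint from $\Gamma_1$ and $\Gamma_2$ respectively. Every point $(y,w)\in A'$ satisfies $y\in A_1$ or $w\in A_2$.

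By property (1) of $K_B$, there is a function $h_1:\wW\to[0,\delta/2]$, with compact support in $\wW\setminus\Gamma_1$, whose time-one map sends $A_1$ into $\{\rho>c\}$. Likewise there is $h_2:\C\to[0,\delta/2]$, with compact support in $\C\setminus\Gamma_2$, whose time-one map sends $A_2$ into $\{s>c\}$. The Hamiltonian $h_1(y)+h_2(w)$ takes values in $[0,\delta]$, and its flow is the product of the two flows. This flow fixes $\Gamma$ pointwise, so it preserves $X\setminus\Gamma$, and at time $1$ it sends $A'$ into $\{\nu>c\}$.

By remark \ref{r:cutoff}, we can cut this Hamiltonian off to one with compact support in $X\setminus\Gamma$ and with the same flow on $A'$. Let $h$ be its pull-back by $\widehat\jmath$, extended by zero. The time-one map of $h$ sends $A$ into $\{\nu\circ\widehat\jmath>c\}$, which is contained in $\{r>1\}$ by \eqref{e:nu}. This proves (1).
\end{proof}

\end{document}
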